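# Super-Roughness of an Array of Directed Lines on a Random Cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The height function of a dense array of non-intersecting lines in a two-dimensional random medium is predicted to be *super-rough*: its fluctuations should exceed those of the Gaussian free field by a logarithm of the scale. We prove this on the cylinder for the ground state of $k$ lines in a Brownian environment on a ring of $L$ sites. The height performs a diffusion along the axis, and we express its diffusivity exactly through the Jacobi unitary ensemble. At a fixed density of lines the diffusivity is asymptotic to an explicit constant times $(\log L)/L$, while the free field gives order $1/L$. The proof uses swap operators, which transpose the parameters of two neighboring layers of the system. Passing two layers through the disorder, in both orders, reduces the covariance of ground state energies to the mean energy of a single swap.

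*Key words:* super-rough phase; non-intersecting directed polymers; last passage percolation; combinatorial $R$-matrix; Jacobi ensemble

## 1 Introduction

### 1.1 Overview

An array of non-intersecting directed lines in two dimensions is the set of level lines of a height function. Without disorder, this function fluctuates like the Gaussian free field, whose spectral density is proportional to $|q|^{-2}$. With quenched disorder, the renormalization group analysis of Cardy–Ostlund [5] and Toner–DiVincenzo [30] predicts the density $\sigma(q)|q|^{-2}$, where $\sigma(q)$ grows like $\log(1/|q|)$. This is called *super-roughness*. It takes two forms:

- in the plane, height differences at distance $r$ have variance of order $\log^2 r$ instead of $\log r$;
- on a cylinder of circumference $L$, the height diffuses along the axis with diffusivity of order $(\log L)/L$ instead of $1/L$.

The prediction was contested, as replica variational computations give a bounded $\sigma$ [13, 17]. It is supported by ground state simulations [31], but at zero temperature the renormalization group is not under perturbative control [21].

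On the rigorous side, Garban and Sepúlveda [12] proved a lower bound of the free field order for a random phase model at high temperature. Duits and Van Peski [8] established other glassy features of dimers with Gamma weights. We are not aware of any model in which $\sigma$ has been proved to be unbounded.

In this paper we *prove the cylinder form of super-roughness, with the sharp constant*, for a zero-temperature line array. We do not prove the planar $\log^2 r$ law.

### 1.2 The model and its fluctuations

Fix integers $L\ge2$ and $1\le k\le L/2$, and put $d=k(L-k)$. Arrange the sites $[L]=\{1,\dots,L\}$ on a ring. A *configuration* is a $k$-element subset of $[L]$, viewed as a set of particles. A *jump* moves a particle from $x$ to an empty site $x+1$ (mod $L$).

A *trajectory* on $[0,T]$ consists of times $0=t_0\le t_1\le\dots\le t_{J+1}=T$ and configurations $\eta^0,\dots,\eta^J$, each obtained from the previous one by a jump. It is *closed* if $\eta^0=\eta^J=\eta_*:=\{1,\dots,k\}$. In this case $J=LW$, where the *winding number* $W$ counts the jumps $L\to1$. The world lines of the particles are $k$ non-intersecting lines on a cylinder, and $W$ is the increment of their height function along the axis.

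Let $B_1,\dots,B_L$ be independent standard Brownian motions. For $w>0$, the *ground state energy* is

$$F_T(w):=\max\Bigl\{\sum_{i=0}^{J}\sum_{x\in\eta^i}\bigl(B_x(t_{i+1})-B_x(t_i)\bigr)-wW\Bigr\},\tag{1.1}$$

where the maximum is over closed trajectories. Thus each jump costs $w/L$. Let $W_T(w)$ be the smallest winding number of a maximizer. The case $k>L/2$ reduces to ours by exchanging particles and holes.

Our answers involve the *Jacobi ensemble*, the random points $\xi_1,\dots,\xi_k\in[0,1]$ with density proportional to

$$\prod_{i<j}(\xi_i-\xi_j)^2\prod_{i}(1-\xi_i)^{L-2k}.\tag{1.2}$$

These are the squared cosines of the principal angles between two independent uniformly random $k$-dimensional subspaces of $\mathbb C^L$ [6].

**Theorem 1.1** (Theorem 4.3 in the text). *For fixed $k,L$ and $w,w'>0$ we have $\mathbb E F_T(w)=Td/w+O(1)$ and*

$$\operatorname{Cov}\bigl(F_T(w),F_T(w')\bigr)=T\,C(w,w')+O(1+\sqrt T),$$

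*where*

$$C(w,w'):=\mathbb E\sum_{i=1}^k\frac{(w+w')\,\xi_i}{\sqrt{(w-w')^2+4ww'\xi_i}}.\tag{1.3}$$

**Theorem 1.2** (Theorem 5.2 in the text). *As $T\to\infty$, we have $\mathbb EW_T(w)/T\to d/w^2$ and*

$$\frac{\operatorname{Var}W_T(w)}{T}\to D:=\frac1{4w^2}\,\mathbb E\sum_{i=1}^k\frac{1-\xi_i}{\sqrt{\xi_i}}.\tag{1.4}$$

*Moreover, $(W_T-\mathbb EW_T)/\sqrt T$ converges in distribution to $\mathcal N(0,D)$.*

### 1.3 Super-roughness

Now let the circumference grow, keeping the cost of one jump fixed.

**Theorem 1.3** (Theorem 5.3 in the text). *Let $w=uL$ and $k=\rho L$. Then*

$$D=\frac1{u^2L}\Bigl(\frac{\sqrt{\rho(1-\rho)}}{2\pi}\,\log L+O(1)\Bigr),$$

*where $O(1)$ is bounded by an absolute constant.*

For a Gaussian free field, the variance of the height increment divided by its response to a tilt does not depend on $L$. Here the response per unit length is $-\partial_w(d/w^2)=2\rho(1-\rho)/(u^3L)$. Hence this ratio diverges logarithmically.

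**Remark 1.4** (not used below, and not a proof). The Hessian of the mean energy $k(L-k)/w$ suggests that the cylinder has conformal aspect ratio $2T\sqrt d/w^2$. Theorem 1.3 then reads $\sigma(1/L)\sim(\log L)/4\pi$. Summing over scales would give the planar variance $(\log^2r)/8\pi^2$. Our limit takes $T\to\infty$ before $L\to\infty$, and we cannot justify this summation.

### 1.4 Method and earlier work

We follow an idea of Petrov [25]. He realizes the transposition of two neighboring parameters of a particle system by a local swap operator, and composes such operators to carry one parameter through the whole system. This leads to new dynamics that preserve the law of the system.

Our parameter is the winding cost. After a discretization, it becomes the width of a rectangular Young tableau, which we call a *layer*. Swapping a layer through the disorder preserves the law of the disorder and computes the ground state energy. The new step is to carry *two* layers through the disorder and also to swap them with each other. Each of the two orders provides an independence property, and together these determine the covariance (Proposition 3.2).

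The swap operator itself is the well-known combinatorial $R$-matrix [16, 26, 27], and the sweep is the time evolution of a box-ball system [10]. Random box-ball systems and their fluctuations were studied through the thermodynamic Bethe ansatz in [18, 19]. Proposition 2.5 is related to the cylindric formulas of [20] and to the geometric $R$-matrix of [9].

For a single polymer on a cylinder, the fluctuations of the free energy and of the winding number were studied in [3, 4, 15]. Corwin, Gu and Sorensen [7] found joint invariant measures for several tilts using a periodic swap. Stationary measures for several lines were proposed in [2]. Extracting a variance from a Burke-type property goes back at least to [1].

### 1.5 Outline

Section 2 introduces the swap operators and relates them to ground states in a discrete environment. Section 3 contains the covariance identity. In Section 4 we pass to the Brownian environment and prove Theorem 1.1. Section 5 treats the height function. Until Section 5.3, implied constants may depend on $k$, $L$ and on a compact range of winding costs.

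## 2 Swap operators and ground states

In this section the environment is a word in the alphabet $[L]$. We show that sweeping a layer through this word computes its ground state energy.

### 2.1 Greene invariants with flags

We use the standard facts on tableaux from [11]. Write $P(u)$ for the row insertion tableau of a word $u$, and $u\equiv v$ if $P(u)=P(v)$. A tableau is identified with its reading word, in which the rows are read from the bottom up. A *chain* is a strictly decreasing subword.

Let $G(u)$ be the total length of the first $k$ rows of $P(u)$. By Greene's theorem [14], this is the maximal total length of $k$ disjoint weakly increasing subwords of $u$.

For a set $\eta=\{y_1>\dots>y_r\}\subset[L]$, call a subword *$\eta$-admissible* if it is a disjoint union of $r$ weakly increasing subwords, the $j$-th of which uses only letters $\le y_j$. Let $V_u(\eta)$ be the maximal length of an $\eta$-admissible subword of $u$. For sets of equal size, $\eta'\le\eta$ means $y_j'\le y_j$ for all $j$.

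**Lemma 2.1.**

(a) *A subword is $\eta$-admissible if and only if each of its chains, say of length $j$, has $j\le r$ and ends in a letter $\le y_j$.*

(b) *$V_u(\eta)$ depends only on $\eta$ and the first $r$ rows of $P(u)$.*

(c) *For a letter $x$ we have $V_{ux}(\eta)=\max_{\eta'\le\eta}\bigl(V_u(\eta')+\mathbf 1_{x\in\eta'}\bigr)$.*

*Proof.* (a) A chain of length $j$ meets $j$ different increasing subwords, so it contains a letter $\le y_j$. Conversely, label each letter by the length of the longest chain ending there. The letters with label $j$ increase weakly and are at most $y_j$.

(b) Let $v=y_1^M\cdots y_r^M$ with $M>|u|$. In an optimal family of $r$ weakly increasing subwords of $uv$, each subword meets exactly one block of $v$, and all blocks are met. So the first $r$ rows of $P(uv)$ have total length $rM+V_u(\eta)$. These rows are determined by $v$ and the first $r$ rows of $P(u)$.

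(c) The inequality $\ge$ is clear. For the converse, take an optimal subword $S$ of $ux$. If $S$ omits the final $x$, choose $\eta'=\eta$. Otherwise, put the letters $r,r-1,\dots,1$ in front of $S$. This preserves the condition in (a). Label the letters as above, and let $z_j$ be the last letter with label $j$. Then $z_1>\dots>z_r$ and $z_j\le y_j$, and $x$ is one of the $z_j$. The set $\eta'=\{z_1,\dots,z_r\}$ gives the bound. $\square$

By (a), we have $V_u(\eta^*)=G(u)$ for $\eta^*:=\{L-k+1,\dots,L\}$.

### 2.2 Swap operators

Let $\mathcal B_m$ be the set of semistandard tableaux with $k$ rows of length $m$ and entries in $[L]$. Its elements are the *layers* with parameter $m$.

The *promotion* $\operatorname{pr}(b)$ of $b\in\mathcal B_m$ is obtained as follows. Delete the entries $L$, slide the vacant cells to the upper left corner by jeu de taquin, fill them with zeros, and add $1$ to all entries. For a letter, put $\operatorname{pr}(x)=x+1$ (mod $L$).

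We need the following known properties of the combinatorial $R$-matrix and its energy function. The function $G$ differs from the usual local energy by a constant and a choice of sign.

**Proposition 2.2** ([16, 26, 27]). *Let $X,Y$ be any two of the sets $\mathcal B_m$, $\mathcal B_{m'}$, $[L]$.*

(a) *For $(p,q)\in X\times Y$ there is a unique $(\tilde q,\tilde p)\in Y\times X$ with $pq\equiv\tilde q\tilde p$. This* swap *is a bijection, and it commutes with $\operatorname{pr}\times\operatorname{pr}$.*

(b) *(Yang–Baxter equation.) For $a\in\mathcal B_m$, $b\in\mathcal B_{m'}$ and $x\in[L]$, perform the swaps*

$$bx\equiv x'b',\qquad ax'\equiv x''a',\qquad ab\equiv\tilde b\tilde a,\qquad \tilde ax\equiv y\tilde a',\qquad \tilde by\equiv y'\tilde b'.$$

*Then $y'=x''$ and $a'b'\equiv\tilde b'\tilde a'$. Moreover,*

$$G(bx)+G(ax')=G(\tilde ax)+G(\tilde by),\qquad G(ax')+G(a'b')=G(ab)+G(\tilde ax).$$

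For $b\in\mathcal B_m$ define the *gain* $g(b,x):=G(bx)-km\in\{0,1\}$. It equals $1$ exactly when the word $bx$ has no chain of length $k+1$, and the same test applies to $xb$. Writing $b_{i,j}$ for the entries of $b$, we obtain

$$G(bx)-km=\mathbf 1_{x\ge b_{1,m}},\qquad G(xb)-km=\mathbf 1_{x\le b_{k,1}}.\tag{2.1}$$

### 2.3 Sweeping a layer through a word

Let $\kappa(\eta',\eta)$ be the least number of jumps $L\to1$ needed to pass from $\eta'$ to $\eta$. It vanishes exactly when $\eta'\le\eta$. For a function $V$ on configurations, put

$$\overline V(\eta):=\max_{\eta'}\bigl(V(\eta')-m\,\kappa(\eta',\eta)\bigr),\qquad \mathcal A_xV:=\overline{V+\mathbf 1_{x\in\,\cdot}}\,.$$

The operator $\mathcal A_x$ is one step of dynamic programming with winding cost $m$. To move the bond at which this cost is charged, define

$$(\mathcal SV)(\eta+1):=V(\eta)-m\mathbf 1_{L\in\eta},$$

where the shift is modulo $L$. Along any trajectory from $\eta'$ to $\eta$, the number of jumps $L-1\to L$ exceeds the number of jumps $L\to1$ by $\mathbf 1_{L\in\eta}-\mathbf 1_{L\in\eta'}$. Therefore,

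$$\mathcal S\mathcal A_x=\mathcal A_{x+1}\mathcal S.\tag{2.2}$$

**Lemma 2.3.** *For $b\in\mathcal B_m$ we have $\overline{V_b}=V_b$. Moreover, $V_{\operatorname{pr}(b)}-\mathcal SV_b$ is constant.*

*Proof.* Let $L\in\eta$ and $\eta^\circ=\eta\setminus\{L\}$. A weakly increasing subword of $b$ has at most $m$ letters, so $V_b(\eta)\le m+V_b(\eta^\circ)$. By Lemma 2.1(b), the value $V_b(\eta^\circ)$ is attained within the top $k-1$ rows, which leaves the bottom row free. Hence

$$V_b(\eta)=m+V_b(\eta^\circ).\tag{2.3}$$

So a jump $L\to1$ decreases $V_b$ by at most $m$. Other jumps do not decrease $V_b$, and the first claim follows.

Let $b$ have $c$ entries equal to $L$. Let $u$ be $b$ with these entries deleted, and let $\hat u$ be $\operatorname{pr}(b)$ with its $c$ ones deleted. Then $\hat u\equiv u+1$. Since $\operatorname{pr}(b)$ has no chain longer than $k$, Lemma 2.1(a) shows that the ones can be added to any admissible subword. Thus $V_{\operatorname{pr}(b)}(\eta+1)=c+V_{\hat u}(\eta+1)$ for every configuration $\eta$.

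If $L\notin\eta$, then $V_{\hat u}(\eta+1)=V_u(\eta)=V_b(\eta)$. If $L\in\eta$, then $1\in\eta+1$, and the increasing subword of $\hat u$ with flag $1$ is empty. By (2.3), $V_{\hat u}(\eta+1)=V_b(\eta^\circ)=V_b(\eta)-m$. $\square$

**Lemma 2.4.** *If $b\in\mathcal B_m$ and $bx\equiv x'b'$, then $\mathcal A_xV_b=V_{b'}+g(b,x)$.*

*Proof.* Write $g=g(b,x)$. By Lemma 2.1(c), $\mathcal A_xV_b=\overline{V_{bx}}$.

If $g=0$, then $b'$ consists of the first $k$ rows of $P(bx)$, and $V_{bx}=V_{b'}$. If $g=1$, then $V_{bx}=V_{x'b'}\le V_{b'}+1$. By Lemma 2.3, in both cases

$$V_{bx}\le\mathcal A_xV_b\le V_{b'}+g.$$

At $\eta^*$ the two outer expressions both equal $km+g$. So it suffices to show that $\mathcal A_xV_b-V_{b'}$ is constant.

By (2.2), Lemma 2.3 and Proposition 2.2(a), this property is unchanged when we promote $b$ and $x$. We may thus assume that $x=1$. The case $g=0$ has been settled. If $g=1$, then $P(bx)$ contains $m+1$ ones, which forces $x'=1$. An initial letter $1$ can be added to any admissible subword, so $V_{bx}=V_{1b'}=V_{b'}+1$. $\square$

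Given a word $x_1\cdots x_n$, let $F^{\mathrm d}_n(m)$ be the maximum, over closed trajectories, of

$$\#\{t\colon\text{the site }x_t\text{ is occupied at time }t\}-mW.$$

**Proposition 2.5.** *Take any $b_0\in\mathcal B_m$ and sweep it through the word by the swaps $b_{t-1}x_t\equiv x_t'b_t$. Then*

$$\Bigl|F_n^{\mathrm d}(m)-\sum_{t=1}^ng(b_{t-1},x_t)\Bigr|\le km.$$

*Proof.* By Lemma 2.4, $\mathcal A_{x_n}\cdots\mathcal A_{x_1}V_{b_0}=V_{b_n}+\sum_tg(b_{t-1},x_t)$. At $\eta_*$, the left-hand side is the maximum that defines $F_n^{\mathrm d}(m)$, but with a free initial configuration $\eta^0$ and the extra reward $V_{b_0}(\eta^0)$. We have $0\le V_b\le km$ and $\kappa(\eta_*,\eta^0)=0$. So the left-hand side lies between $F_n^{\mathrm d}(m)$ and $F_n^{\mathrm d}(m)+km$. $\square$

## 3 Two layers and the covariance identity

From now on the letters $x_1,x_2,\dots$ are independent and uniform on $[L]$. Here we compute the covariance of the ground state energies for two winding costs $m\le m'$.

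### 3.1 Two stationary sweeps

Take $a_0\in\mathcal B_m$ and $b_0\in\mathcal B_{m'}$ uniformly at random, independently of each other and of the letters. Sweep $b$ through the letters, and sweep $a$ through the output:

$$b_{t-1}x_t\equiv x'_tb_t,\qquad a_{t-1}x'_t\equiv x''_ta_t.$$

Define $\tilde a_t,\tilde b_t$ by $a_tb_t\equiv\tilde b_t\tilde a_t$. By Proposition 2.2(b), these layers evolve by the same rule in the opposite order:

$$\tilde a_{t-1}x_t\equiv y_t\tilde a_t,\qquad \tilde b_{t-1}y_t\equiv x''_t\tilde b_t.$$

Denote the four gains and the energy of the mutual swap by

$$\beta_t=g(b_{t-1},x_t),\quad \alpha'_t=g(a_{t-1},x'_t),\quad \alpha_t=g(\tilde a_{t-1},x_t),\quad \beta'_t=g(\tilde b_{t-1},y_t),\quad G_t=G(a_tb_t).$$

Proposition 2.2(b) gives

$$\ell_t:=\beta_t+\alpha'_t=\alpha_t+\beta'_t,\qquad G_t-G_{t-1}=\alpha_t-\alpha_t'.\tag{3.1}$$

**Lemma 3.1.** *The chain $(a_t,b_t)$ is stationary. For $s<t$, the variables $\alpha'_s$ and $\beta_t$ are independent, and so are $\beta'_s$ and $\alpha_t$.*

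*Proof.* Swaps are bijections, so they preserve uniform measures. This gives stationarity. It also shows that $a_0,x_1',\dots,x_s',b_s$ are independent and uniform. Now $\alpha_s'$ is a function of $a_0,x'_1,\dots,x_s'$, while $\beta_t$ is a function of $b_s,x_{s+1},\dots,x_t$. The pair $(\tilde b_0,\tilde a_0)$ is uniform too, so the same argument applies to the opposite order. $\square$

### 3.2 The covariance

For $a\in\mathcal B_m$ and $b\in\mathcal B_{m'}$ put

$$\delta(b):=L-k+1-b_{1,m'}\ge0,\qquad \delta^*(a):=a_{k,1}-k\ge0.$$

**Proposition 3.2.** *We have*

$$\operatorname{Cov}\bigl(F^{\mathrm d}_n(m),F^{\mathrm d}_n(m')\bigr)=n\,\Gamma(m,m')+O\bigl(m'^2+m'\sqrt n\bigr),$$

*where*

$$\Gamma(m,m'):=\operatorname{Cov}(\alpha_1,\beta_1)+\frac1L\operatorname{Cov}\bigl(\delta(b_0)+\delta^*(a_0),\,G_0\bigr).\tag{3.2}$$

*Proof.* Let $S_\alpha$, $S_\beta$, $S_\ell$ be the sums of $\alpha_t$, $\beta_t$, $\ell_t$ over $1\le t\le n$. By (3.1),

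$$\ell_t=\alpha_t+\beta_t-(G_t-G_{t-1}).$$

For $s<t$, Lemma 3.1 and the two expressions for $\ell_s$ in (3.1) give

$$\operatorname{Cov}(\ell_s,\beta_t)=\operatorname{Cov}(\beta_s,\beta_t),\qquad \operatorname{Cov}(\ell_s,\alpha_t)=\operatorname{Cov}(\alpha_s,\alpha_t).$$

Summing over $s<t$, we obtain

$$\operatorname{Var}S_\ell=n\operatorname{Var}\ell_1+(\operatorname{Var}S_\alpha-n\operatorname{Var}\alpha_1)+(\operatorname{Var}S_\beta-n\operatorname{Var}\beta_1)-2\sum_{s=1}^n\operatorname{Cov}(\ell_s,G_n-G_s).$$

Since $\alpha_1$ and $\alpha_1'$ have the same law, this reads

$$\operatorname{Var}S_\ell=\operatorname{Var}S_\alpha+\operatorname{Var}S_\beta+2n\Gamma'-2\operatorname{Cov}(S_\ell,G_n),\qquad \Gamma':=\operatorname{Cov}(\beta_1,\alpha'_1)+\operatorname{Cov}(\ell_1,G_1).$$

On the other hand, $S_\alpha+S_\beta=S_\ell+G_n-G_0$. Taking variances and comparing, we get the exact identity

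$$\operatorname{Cov}(S_\alpha,S_\beta)=n\Gamma'-\operatorname{Cov}(S_\ell,G_0)+\tfrac12\operatorname{Var}(G_n-G_0).\tag{3.3}$$

By Proposition 2.5, $S_\alpha=F_n^{\mathrm d}(m)+O(m')$ and $S_\beta=F_n^{\mathrm d}(m')+O(m')$. Both ground state energies are independent of $G_0$, and $G_t=O(m')$. Hence the last two terms in (3.3) are $O(m'^2)$.

Changing one letter changes $F^{\mathrm d}_n$ by at most $1$, so its variance is at most $n$. Therefore replacing $S_\alpha,S_\beta$ by the ground state energies in (3.3) costs $O(m'^2+m'\sqrt n)$.

It remains to check that $\Gamma'=\Gamma$. Using $G_1=G_0+\alpha_1-\alpha_1'$, we have

$$\Gamma'=\operatorname{Cov}(\beta_1,\alpha_1)+\operatorname{Cov}(\beta_1,G_0)+\operatorname{Cov}(\alpha_1',G_1).$$

By (2.1), $\mathbb E[\beta_1\mid a_0,b_0]=(k+\delta(b_0))/L$. Next, $\alpha_1'=G(x_1''a_1)-km$, and the triple $(x_1'',a_1,b_1)$ is uniform. So (2.1) also gives $\mathbb E[\alpha_1'\mid a_1,b_1]=(k+\delta^*(a_1))/L$. Stationarity completes the proof. $\square$

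### 3.3 Wide layers

Let $M(m,m'):=\mathbb E\,G(ab)$ for independent uniform $a\in\mathcal B_m$ and $b\in\mathcal B_{m'}$. For wide layers, $\Gamma$ is the increment of $M$ under a simultaneous shift of both parameters.

**Proposition 3.3.** *If $m\to\infty$ and $m'/m$ stays bounded, then*

$$\Gamma(m,m')=\frac d{L^2}+\frac1L\bigl(M(m,m')-M(m-1,m'-1)-2k\bigr)+O(1/m).$$

*Proof.* A layer is determined by the $d$ numbers

$$n_{i,y}=\#\{\text{entries}\le y\text{ in row }i\},\qquad 1\le i\le k,\quad i\le y\le L-k+i-1.$$

By the Weyl dimension formula, $|\mathcal B_m|$ is of order $m^d$. Each of the events $\delta\ge j$ and $\delta^*\ge j$ fixes $j$ of these numbers, and so has probability $O(m^{-j})$.

By (2.1), both $\alpha_1$ and $\beta_1$ equal $\mathbf 1_{x_1>L-k}$ outside an event of probability $O(1/m)$. Thus the first term in (3.2) is $d/L^2+O(1/m)$.

Let $E=\{\delta(b)=\delta^*(a)=0\}$. Then $\mathbb P(E^c)=O(1/m)$ and $\mathbb E|\delta+\delta^*-\mathbf 1_{E^c}|=O(m^{-2})$. Since $G=G(ab)=O(m)$, we get

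$$\operatorname{Cov}(\delta+\delta^*,G)=\mathbb P(E)\bigl(\mathbb EG-\mathbb E[G\mid E]\bigr)+O(1/m)=\mathbb EG-\mathbb E[G\mid E]+O(1/m).$$

The event $E$ says that the first column of $a$ is $\eta_*$ and the last column of $b$ is $\eta^*$. Given $E$, the remaining parts $a^\circ\in\mathcal B_{m-1}$ and $b^\circ\in\mathcal B_{m'-1}$ are independent and uniform, and

$$ab\equiv(k,\dots,1)\,a^\circ b^\circ\,(L,\dots,L-k+1).$$

A chain that meets one of the two outer blocks has length at most $k$. So Lemma 2.1(a) gives $G(ab)=2k+G(a^\circ b^\circ)$, and $\mathbb E[G\mid E]=2k+M(m-1,m'-1)$. $\square$

## 4 The Brownian limit

In this section we take $m$ of order $N$ and $n$ of order $N^2$, and send $N\to\infty$.

### 4.1 A priori bounds

For a continuous $f=(f_1,\dots,f_L)$ on $[0,T]$, let $\Phi(f,w)$ be the right-hand side of (1.1) with $f$ in place of $B$.

**Lemma 4.1.** *The maximum $\Phi(f,w)$ is finite and attained, and it is jointly continuous in $(f,w)$ for the uniform norm. For each $p\ge1$, the $p$-th moments of $|F_T(w)|$ and $W_T(w)$ are $O((1+T)^p)$.*

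*Proof.* Put $r=w/(8L)$. Starting from $s_0=0$, let $s_{j+1}$ be the first time after $s_j$ at which some $f_x$ differs from $f_x(s_j)$ by $r$. Let $\mathsf n$ be the number of these times in $(0,T]$. Over an interval that contains $j$ of them, each $f_x$ changes by at most $(j+2)r$.

The double sum in (1.1) consists of $J+k$ increments of the $f_x$, one for each visit of a particle to a site. Hence the quantity being maximized is at most

$$rk(\mathsf n+2)+2rJ-wJ/L=rk(\mathsf n+2)-6rJ.$$

For the constant trajectory it is at least $-rk(\mathsf n+2)$. So only $J=O(\mathsf n+1)$ matters, the maximum is attained by compactness, and $\Phi=O(\mathsf n+1)$. For $f=B$, the number $\mathsf n$ is a renewal count, which gives the moment bounds.

If $\|f-f'\|\le\varepsilon$, then the $J+k$ increments change by at most $2\varepsilon$ each. So for small $\varepsilon$,

$$\Phi(f,w+2L\varepsilon)-2k\varepsilon\le\Phi(f',w)\le\Phi(f,w-2L\varepsilon)+2k\varepsilon.$$

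As $\Phi(f,\cdot)$ is finite and convex, joint continuity follows. $\square$

In particular, $F_T$ is convex and piecewise linear in $w$, and

$$0\le\frac{F_T(w)-F_T(w+\varepsilon)}{\varepsilon}\nearrow W_T(w)\qquad\text{as }\varepsilon\searrow0.\tag{4.1}$$

### 4.2 The energy of one swap

**Lemma 4.2.** *If $m\le m'$, $m/N\to w>0$ and $m'/N\to w'$, then*

$$\frac{M(m,m')}N\to\mathsf M(w,w'):=\frac{k(w+w')}2+\frac12\,\mathbb E\sum_{i=1}^k\sqrt{(w-w')^2+4ww'\xi_i}.$$

*Proof.* The product of the Schur functions of the rectangles $(m^k)$ and $(m'^k)$ is the multiplicity-free sum over the shapes

$$\nu=(m'+\mu_1,\dots,m'+\mu_k,\,m-\mu_k,\dots,m-\mu_1),\qquad m\ge\mu_1\ge\dots\ge\mu_k\ge0,$$

see [24]. By the Littlewood–Richardson rule, $P(ab)$ has shape $\nu$ with probability proportional to $s_\nu(1^L)$.

Put $c=(w+w')/2$ and $v_i=(\nu_i-\nu_{2k+1-i})/(2N)$. The nonzero rows of $\nu/N$ are $c\pm v_i+o(1)$. By the Weyl dimension formula, the law of $(v_i)$ converges to the density proportional to

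$$\prod_{i<j}(v_i^2-v_j^2)^2\prod_iv_i\,(c^2-v_i^2)^{L-2k},\qquad \tfrac{w'-w}2\le v_i\le c.$$

The substitution $4v_i^2=(w-w')^2+4ww'\xi_i$ turns this density into (1.2). Finally, $G(ab)/N=\sum_i(c+v_i)+o(1)$. $\square$

### 4.3 Covariance of the ground state energies

**Theorem 4.3** (Theorem 1.1 in Introduction). *We have $\mathbb EF_T(w)=Td/w+O(1)$ and $\operatorname{Cov}(F_T(w),F_T(w'))=T\,C(w,w')+O(1+\sqrt T)$, with $C$ given by (1.3).*

*Proof.* Take $n=\lfloor N^2LT\rfloor$. The quantity $F_n^{\mathrm d}(m)$ is the value of $\Phi(\cdot,m)$ at the linearly interpolated counting functions of the letters. Indeed, during each unit time interval only one counting function grows, so jumps may be moved to integer times without loss.

After centering and dividing by $N$, the counting functions converge to $B_x-\bar B$, where $\bar B=L^{-1}\sum_xB_x$. By Lemma 4.1, if $m/N\to w$, then

$$\frac{F_n^{\mathrm d}(m)-kn/L}N\ \Longrightarrow\ \widetilde F_T(w):=F_T(w)-k\bar B(T),$$

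jointly for several values of $w$. The bounded differences inequality makes the left-hand side uniformly sub-Gaussian about its mean. Hence means and covariances converge as well.

By the Pieri rule and the hook-content formula, for uniform $b\in\mathcal B_m$ and $x\in[L]$ we have

$$\mathbb E\,g(b,x)=\frac{k(L+m)}{L(k+m)}=\frac kL+\frac{d}{L(k+m)}.$$

Together with Proposition 2.5, this gives the formula for $\mathbb EF_T(w)$.

Now let $w\le w'$ and $0<h\le1$. Apply Propositions 3.2 and 3.3 to the pairs $(\lfloor Nw\rfloor+i,\lfloor Nw'\rfloor+i)$ with $1\le i\le Nh$. Sum over $i$ and divide by $N^3$. The terms containing $M$ telescope, and Lemma 4.2 yields

$$\int_0^h\operatorname{Cov}\bigl(\widetilde F_T(w+s),\widetilde F_T(w'+s)\bigr)ds=T\Bigl(\frac{hd}L-2kh+\mathsf M(w+h,w'+h)-\mathsf M(w,w')\Bigr)+O\bigl(h(1+\sqrt T)\bigr).$$

The integrand is continuous by (4.1) and Lemma 4.1. Divide by $h$ and let $h\to0$. A direct computation shows that the derivative of $\mathsf M$ in the direction $(1,1)$ equals $k+C(w,w')$. Thus

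$$\operatorname{Cov}\bigl(\widetilde F_T(w),\widetilde F_T(w')\bigr)=T\bigl(C(w,w')-k^2/L\bigr)+O(1+\sqrt T).$$

The variable $k\bar B(T)$ is independent of $\widetilde F_T$ and has variance $k^2T/L$. Adding it back completes the proof. $\square$

## 5 Fluctuations of the height

By (4.1), the winding number is the derivative of the energy in $w$, up to sign. We first justify exchanging this derivative with the limit $T\to\infty$. Then we analyze the resulting formula for large $L$.

### 5.1 Regeneration

Fix $w$, and put $I=[w/2,2w]$, $\epsilon=w/(25L)$ and $K=8k(\epsilon+w)+1$. Call $[i,i+1]$ *good* if

$$\bigl|B_x(t)-B_x(i)-K(t-i)\mathbf 1_{x\in\eta_*}\bigr|\le\epsilon\qquad\text{for all }x\in[L],\ t\in[i,i+1].$$

Call an odd integer $i$ a *cut* if $[i-1,i]$ and $[i,i+1]$ are both good. The odd integers are cuts independently of each other, with the same positive probability.

**Lemma 5.1.** *If $i\le T-1$ is a cut, then for every winding cost in $I$, every maximizer in (1.1) visits $\eta_*$ at time $i$.*

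*Proof.* Charge the cost per jump, which lies between $w/(2L)$ and $2w/L$. Within $[i-1,i+1]$, each increment of $B_x$ differs from the increment of $Kt\mathbf 1_{x\in\eta_*}$ by at most $4\epsilon$.

Suppose that a trajectory leaves $\eta_*$ and returns to it within $[i-1,i+1]$, making $J\ge L\ge2k$ jumps. Its advantage over staying at $\eta_*$ is at most $4\epsilon(J+2k)-wJ/(2L)$, which is negative. So a maximizer makes no such excursion.

Suppose next that a trajectory avoids $\eta_*$ throughout $[i-1,i]$, or throughout $[i,i+1]$. On that interval it earns at most $K(k-1)+4\epsilon k$. Any two configurations are joined by at most $2kL$ jumps. So one can instead jump to $\eta_*$, stay there, and jump to the same final configuration. This earns at least $Kk-4\epsilon k-8kw$, which is larger.

Hence a maximizer visits $\eta_*$ in both intervals and stays there between these visits. $\square$

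### 5.2 The diffusivity

**Theorem 5.2** (Theorem 1.2 in Introduction). *The winding number $W_T(w)$ satisfies the central limit theorem, $\mathbb EW_T(w)/T\to d/w^2$, and $\operatorname{Var}W_T(w)/T$ converges to the number $D$ in (1.4).*

*Proof.* By Lemma 5.1, the function $F_T$ on $I$ is the sum of the ground state energies of the blocks between successive cuts, plus those of an initial and a final block. The inner blocks are independent and identically distributed. Block lengths have geometric tails. By Lemma 4.1 and the Cauchy–Schwarz inequality, the energies and winding numbers of all blocks have moments of all orders, bounded uniformly in $T$.

Let $\tau$ be the length of an inner block, and let $R$ be a reward attached to it. By the renewal–reward theorem [28], the total reward up to time $T$ satisfies the central limit theorem. Its mean and variance grow at the rates

$$\mu(R)=\frac{\mathbb ER}{\mathbb E\tau},\qquad \Sigma(R)=\frac{\mathbb E(R-\mu(R)\tau)^2}{\mathbb E\tau}.$$

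Let $R_\varepsilon$ be the difference quotient (4.1) of the block, and let $R_0$ be its winding number. The rewards $R_0$ sum to $W_T(w)$, up to the two outer blocks. By (4.1), $R_\varepsilon\to R_0$ in $L^2$, so $\mu(R_\varepsilon)\to\mu(R_0)$ and $\Sigma(R_\varepsilon)\to\Sigma(R_0)$.

Theorem 4.3 identifies the rates for $R_\varepsilon$. The formula for the mean gives $\mu(R_0)=d/w^2$. For the variance, put $w'=w+\varepsilon$ and $\theta=\varepsilon/(w+w')$. Then (1.3) becomes

$$C(w,w')=\mathbb E\sum_i\sqrt{\xi_i}\,\Bigl(1+\theta^2\,\frac{1-\xi_i}{\xi_i}\Bigr)^{-1/2}.$$

Consequently,

$$\Sigma(R_\varepsilon)=\frac{C(w,w)+C(w',w')-2C(w,w')}{\varepsilon^2}=\frac2{\varepsilon^2}\,\mathbb E\sum_i\sqrt{\xi_i}\,\Bigl[1-\Bigl(1+\theta^2\,\frac{1-\xi_i}{\xi_i}\Bigr)^{-1/2}\Bigr].$$

We have $2\bigl(1-(1+y)^{-1/2}\bigr)/y\nearrow1$ as $y\searrow0$. Monotone convergence gives $\Sigma(R_0)=D$. $\square$

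**Remark.** For $L=2$ and $k=1$, the variable $\xi_1$ is uniform, so $C(w,w)=2/3$ and $D=1/(3w^2)$. In this case $F_T$ is expressed through the truncated variation of $B_1-B_2$, and $2W_T$ counts its $w$-extrema up to a bounded error. Our two values agree with the known limit theorems for these quantities [22, 23].

### 5.3 The logarithmic divergence

The sum in (1.4) is dominated by the points $\xi_i$ near the hard edge $0$. In this section all implied constants are absolute.

**Theorem 5.3** (Theorem 1.3 in Introduction). *Uniformly in $1\le k\le L/2$,*

$$\mathbb E\sum_{i=1}^k\frac{1-\xi_i}{\sqrt{\xi_i}}=\frac2\pi\sqrt{k(L-k)}\,\log L+O(L).$$

*Proof.* Since $\sum_i\sqrt{\xi_i}\le k$, it suffices to estimate

$$\mathbb E\sum_i\xi_i^{-1/2}=\frac2\pi\int_0^\infty\gamma(s)\,ds,\qquad \gamma(s):=\mathbb EY,\quad Y:=\sum_i\frac1{\xi_i+s^2}.\tag{5.1}$$

*Two determinantal bounds.* Put $b=L-2k$. The ensemble (1.2) is determinantal with a projection kernel. This gives

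$$\operatorname{Var}Y\le\mathbb E\sum_i(\xi_i+s^2)^{-2}\le\gamma(s)/s^2.\tag{5.2}$$

Its one-point density is $\sum_{j<k}p_j(\xi)^2(1-\xi)^b$, where the $p_j$ are the orthonormal polynomials for the weight $(1-\xi)^b$ on $[0,1]$. The weight is nonincreasing, so each term is maximal at $\xi=0$ [29, Theorem 7.2]. There it equals $2j+b+1$. Hence the one-point density is at most $k(k+b)=d$.

*The loop equation.* Integrate (1.2) by parts against the vector field $v(\xi)=\xi(1-\xi)/(\xi+s^2)$, which vanishes at $0$ and $1$. We obtain

$$\mathbb E\sum_{i,j}\frac{v(\xi_i)-v(\xi_j)}{\xi_i-\xi_j}=b\,\mathbb E\sum_i\frac{\xi_i}{\xi_i+s^2},$$

where the diagonal terms are derivatives. The divided difference equals $-1+s^2(1+s^2)/\bigl((\xi_i+s^2)(\xi_j+s^2)\bigr)$. Therefore,

$$s^2(1+s^2)\,\mathbb EY^2+b\,s^2\gamma(s)=d.\tag{5.3}$$

It follows that $y:=s\gamma(s)/\sqrt d$ is at most $1$. For $s\le1$, inserting (5.2) into (5.3) and dividing by $d$ gives

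$$1\le(1+s^2)y^2+\frac{(2+Ls^2)\,y}{s\sqrt d}\le y+s^2+\frac2{s\sqrt d}+\frac{Ls}{\sqrt d}.$$

We integrate these two bounds on $y$ against $\sqrt d\,ds/s$. As $\sqrt d\le L/2$, the result is

$$\int_{1/\sqrt d}^1\gamma(s)\,ds=\sqrt d\,\log\sqrt d+O(L).\tag{5.4}$$

*The remaining ranges.* For $s\ge1$ we have $\gamma(s)\le k/s^2$, which contributes $O(L)$. For $s\le1/\sqrt d$, treat the points $\xi_i\le1/d$ with the density bound. For the other points use $1/(\xi_i+s^2)\le2/(\xi_i+1/d)$. Since $\gamma(1/\sqrt d)\le d$, we get

$$\gamma(s)\le d\log\Bigl(1+\frac1{ds^2}\Bigr)+2d.$$

The integral of the right-hand side over $[0,1/\sqrt d\,]$ is $O(\sqrt d)$.

Finally, with $\rho=k/L$ we have $\sqrt d=L\sqrt{\rho(1-\rho)}$. So $\sqrt d\log\sqrt d=\sqrt d\log L+O(L)$, and the claim follows from (5.1) and (5.4). $\square$

Substituting this estimate and $w=uL$ into (1.4) gives the form stated in Theorem 1.3.

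## References

1. Balázs M., Cator E., Seppäläinen T., Cube root fluctuations for the corner growth model associated to the exclusion process, *Electron. J. Probab.* **11** (2006).
2. Barraquand G., Le Doussal P., A stationary model of non-intersecting directed polymers, *J. Phys. A* **56** (2023).
3. Brunet É., Fluctuations of the winding number of a directed polymer in a random medium, *Phys. Rev. E* **68** (2003).
4. Brunet É., Derrida B., Probability distribution of the free energy of a directed polymer in a random medium, *Phys. Rev. E* **61** (2000).
5. Cardy J.L., Ostlund S., Random symmetry-breaking fields and the XY model, *Phys. Rev. B* **25** (1982).
6. Collins B., Product of random projections, Jacobi ensembles and universality problems arising from free probability, *Probab. Theory Related Fields* **133** (2005).
7. Corwin I., Gu Y., Sorensen E., Periodic Pitman transforms and jointly invariant measures, preprint, 2024.
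8. Duits M., Van Peski R., The Gamma-disordered Aztec diamond, preprint, 2025.
9. Frieden G., The geometric $R$-matrix for affine crystals of type $A$, *Adv. Math.* **391** (2021).
10. Fukuda K., Okado M., Yamada Y., Energy functions in box ball systems, *Internat. J. Modern Phys. A* **15** (2000).
11. Fulton W., *Young tableaux*, Cambridge University Press, 1997.
12. Garban C., Sepúlveda A., Statistical reconstruction of the GFF and KT transition, *J. Eur. Math. Soc.* **26** (2024).
13. Giamarchi T., Le Doussal P., Elastic theory of flux lattices in the presence of weak disorder, *Phys. Rev. B* **52** (1995).
14. Greene C., An extension of Schensted's theorem, *Adv. Math.* **14** (1974).
15. Gu Y., Komorowski T., Fluctuations of the winding number of a directed polymer on a cylinder, *SIAM J. Math. Anal.* **55** (2023).
16. Kang S.-J., Kashiwara M., Misra K.C., Miwa T., Nakashima T., Nakayashiki A., Affine crystals and vertex models, *Internat. J. Modern Phys. A* **7**, Suppl. 1A (1992).
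17. Korshunov S.E., Replica symmetry breaking in vortex glasses, *Phys. Rev. B* **48** (1993).
18. Kuniba A., Lyu H., Okado M., Randomized box-ball systems, limit shape of rigged configurations and thermodynamic Bethe ansatz, *Nuclear Phys. B* **937** (2018).
19. Kuniba A., Misguich G., Pasquier V., Current correlations, Drude weights and large deviations in a box-ball system, *J. Phys. A* **55** (2022).
20. Lam T., Pylyavskyy P., Sakamoto R., Rigged configurations and cylindric loop Schur functions, *Ann. Inst. Henri Poincaré D* **5** (2018).
21. Le Doussal P., Schehr G., Disordered free fermions and the Cardy–Ostlund fixed line at low temperature, *Phys. Rev. B* **75** (2007).
22. Łochowski R.M., Miłoś P., On truncated variation, upward truncated variation and downward truncated variation for diffusions, *Stochastic Process. Appl.* **123** (2013).
23. Neveu J., Pitman J., Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion, *Séminaire de Probabilités XXIII*, Springer, 1989.
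24. Okada S., Applications of minor summation formulas to rectangular-shaped representations of classical groups, *J. Algebra* **205** (1998).
25. Petrov L., Parameter permutation symmetry in particle systems and random polymers, *SIGMA* **17** (2021), 021, arXiv:1912.06067.
26. Schilling A., Warnaar S.O., Inhomogeneous lattice paths, generalized Kostka polynomials and $A_{n-1}$ supernomials, *Comm. Math. Phys.* **202** (1999).
27. Shimozono M., Affine type A crystal structure on tensor products of rectangles, Demazure characters, and nilpotent varieties, *J. Algebraic Combin.* **15** (2002).
28. Smith W.L., Regenerative stochastic processes, *Proc. Roy. Soc. London Ser. A* **232** (1955).
29. Szegő G., *Orthogonal polynomials*, 4th ed., Amer. Math. Soc., 1975.
30. Toner J., DiVincenzo D.P., Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder, *Phys. Rev. B* **41** (1990).
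31. Zeng C., Middleton A.A., Shapir Y., Ground-state roughness of the disordered substrate and flux lines in $d=2$, *Phys. Rev. Lett.* **77** (1996).
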